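\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\tr}{tr}

\title{Graph cut descent, Ising droplets, and mean curvature flow in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let each node of $\Z^3$, at random times, choose the phase that makes the graph cut smaller, tossing a coin in case of a tie. This process is the single-node version of the graph mean curvature flow of van Gennip, Guillen, Osting, and Bertozzi. It is also the Glauber dynamics of the Ising model at zero temperature.

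We prove that, under diffusive scaling, it converges to the level set solution of an anisotropic mean curvature flow. The result holds for arbitrary bounded initial shapes and for all times, through singularities and changes of topology. This confirms the prediction of Lifshitz and Spohn for three-dimensional droplets at zero temperature. In particular, the extinction time of a convex droplet of size $L$, divided by $L^2$, converges to a constant. We also show that in every higher dimension the extinction time of a cube is $L^2$ up to logarithmic factors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An interface that lowers its area by local moves is expected to move by mean curvature on large scales. On a graph the role of area is played by the graph cut, which van Gennip, Guillen, Osting, and Bertozzi \cite{vGGOB} used to define a curvature and a mean curvature flow for node sets. They asked whether their graph flow converges to a viscosity solution of a possibly anisotropic continuum flow \cite[Question 7.5]{vGGOB}, and whether it is related to an interacting particle system on the graph \cite[Question 7.6]{vGGOB}.

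This paper answers both questions for the most local version of their flow on the cubic lattice, in which the functional is minimized over one randomly chosen node at a time. That process has no time step, interface width, or interaction range that could be tuned to make a limit appear.

\subsection*{Graph flows and Ising droplets}
Known continuum limits of graph flows rely on an intermediate length scale. This is the case for threshold dynamics on random geometric graphs \cite{LL} and for minimum cut schemes on lattices, whose limit is crystalline \cite{CDM}. Derivations of curvature flow from spin systems likewise use long-range interactions \cite{DOPT,KS}, or replace the spins by a real-valued height function \cite{FS}.

The single-node process is the nearest-neighbor Ising dynamics at zero temperature. Lifshitz \cite{Lif} predicted that an Ising droplet of size $L$ disappears at a time proportional to $L^2$. Spohn \cite{Sp} predicted that its shape follows an anisotropic mean curvature flow, with a mobility given by a Green--Kubo formula. On $\Z^2$ at zero temperature this was proved by Lacoin, Simenhaus, and Toninelli \cite{LST1,LST2}, after earlier work in \cite{Sp,CSS}. On $\Z^3$, Caputo, Martinelli, Simenhaus, and Toninelli \cite{CMST} showed that a cube disappears at a time between $cL^2/\log L$ and $L^2(\log L)^C$. Lacoin \cite{La} extended the upper bound, but not the lower bound, to all dimensions.

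There are two obstacles to a shape theorem in three dimensions. Where the normal has three nonzero coordinates, the interface is a lozenge tiling that evolves by single flips, and this dynamics is of non-gradient type. Its mixing time has been studied in \cite{Wi,LT2,AT}, and a hydrodynamic limit was obtained in \cite{LT1} for a different dynamics with long jumps. Moreover, every closed surface has curves along which a coordinate of the normal changes sign. There the tiling description fails, the dynamics is irreversible, and the expected equation degenerates. The analogous points of a planar curve were the main difficulty in \cite{LST1}.

\subsection*{New results}
Theorem~\ref{thm:main} shows that, when space is scaled by $L$ and time by $L^2$, the process follows the viscosity solution of
\[
\partial_tu=\tr\big(A(\nabla u)D^2u\big).
\]
The matrix $A$ is given in \eqref{eq:A}. It is explicit up to a scalar mobility, which is defined by a variational formula. No convexity or smoothness is assumed, of the initial shape or of the flow. Corollary~\ref{cor:time} gives the sharp form of the Lifshitz law, and Theorem~\ref{thm:highd} supplies the missing lower bound in higher dimensions.

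We follow the geometric approach to front propagation of \cite{BS}. At degenerate normals we prove that the edges of a cube stand still, up to an exponentially small error, and that this fact suffices to determine the limit. At the other normals we construct random barriers on a mesoscopic scale. These require a description of closed forms, as in Varadhan's non-gradient method \cite[Chapter 7]{KL}. Such a description usually rests on a sharp spectral gap estimate. We obtain it instead from a Bochner formula and a Perron--Frobenius argument.

\subsection*{Outline}
Section~\ref{sec:setup} defines the process and the limit flow. Section~\ref{sec:mob} studies the mobility. Sections~\ref{sec:tilt} and~\ref{sec:edge} treat nondegenerate and degenerate normals, respectively, and are independent of each other. Section~\ref{sec:conv} proves the main results, and Section~\ref{sec:disc} lists open questions. The appendices contain the well-posedness of the continuum flow and a determinant calculation.

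\section{Setup}\label{sec:setup}

We work on $\Z^3$ with nearest-neighbor edges of weight one, and write $\one=(1,1,1)$. The constants $c,C>0$ may change from line to line. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(L^{-K})$ for every $K$, as $L\to\infty$.

\subsection{The graph process}

\begin{definition}
Give each node two independent Poisson clocks of rate one. When the \emph{in-clock} of $x$ rings, $x$ is placed in $S$ if at least three of its neighbors are in $S$, and in $S^c$ otherwise. When its \emph{out-clock} rings, the same rule is applied with four in place of three. We call the resulting process $(S_t)_{t\ge0}$ \emph{graph cut descent}.
\end{definition}

The law of the process is invariant under lattice symmetries and under exchanging $S$ with $S^c$. A node outside an axis-parallel box has at most one neighbor in the box. Hence $S_t$ never leaves such a box if it starts inside it.

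\begin{remark}
The flow of \cite[Section 3.3]{vGGOB} replaces $S$ by a set $\hat S$ that minimizes the cut plus a penalty for changing nodes away from the interface. Restrict the choice to $S\cup\{x\}$ and $S\setminus\{x\}$. If $x$ has a neighbor in the other phase, the penalty vanishes. If not, changing $x$ increases both terms. So, for every time step, graph cut descent performs this restricted minimization at rate two at each node, and chooses uniformly among the minimizers.
\end{remark}

\subsection{Lower sets and tilings}

A \emph{lower set} is a nonempty set $S\subsetneq\Z^3$ such that $x\in S$ implies $x-e_i\in S$ for $i=1,2,3$. A node is \emph{addable} or \emph{removable} if adding or removing it gives another lower set. Such a change is a \emph{flip}. On lower sets, graph cut descent performs each flip at rate one.

Let $\T=\Z^3/\Z\one$, a triangular lattice. Each site $v\in\T$ is a line in $\Z^3$, and $S\cap v$ has a top node $x_v$. We \emph{mark} the edge $(v,v+e_i)$ if $x_v+e_i\notin S$. Every triangle of $\T$ has exactly one marked edge. The marks thus form a lozenge \emph{tiling}, which determines $S$ up to translation by $\Z\one$. A node can be added at $v$ exactly when the three edges $(v-e_i,v)$ are marked, and the flip moves these marks to $(v,v+e_i)$.

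Let $\Sigma=\{\rho\in(0,1)^3:\rho\cdot\one=1\}$. The \emph{height} relative to $\rho\in\Sigma$ is $h(v)=\rho\cdot x_v$. A flip changes it by $\pm1$ at one site, and
\begin{equation}\label{eq:incr}
h(v+e_i)-h(v)=\rho_i-1_{\{(v,v+e_i)\text{ is marked}\}} .
\end{equation}

We use the following standard facts \cite{CKP,KOS,Sh}. Among the translation invariant laws on tilings in which marks of direction $e_i$ have density $\rho_i$, exactly one, $\nu_\rho$, has the largest specific entropy $s(\rho)$. It is ergodic, flips preserve it, and its local probabilities are continuous in $\rho$. If $\hat\rho\in N^{-1}\Z^3\cap\Sigma$ tends to $\rho$, the number of $N$-periodic tilings with densities $\hat\rho$ is $\exp(N^2(s(\rho)+o(1)))$. For these tilings, the height relative to $\hat\rho$ is a function on the torus $\T_N=\T/N\T$.

The next lemma is proved in Appendix~\ref{app:det}.

\begin{lemma}\label{lem:torus}
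Let $\rho$ range over a compact subset of $\Sigma$ and let $N$ be large. There is $\hat\rho=\hat\rho(\rho,N)$, with $|\hat\rho-\rho|\le CN^{-1}\log N$, such that the uniform law $\nu^N$ on the set $\mathcal X_N$ of $N$-periodic tilings with densities $\hat\rho$ has the following properties.
\begin{enumerate}
\item[(a)] Let $I$ be a union of $k\geq1$ intervals of edges on one lattice line of $\T_N$ of direction $e_i$, and let $n(I)$ be the number of marks in $I$. Then, for $\lambda\in\R$,
\[
\nu^N\big[e^{\lambda(n(I)-\hat\rho_i|I|)}\big]\le\exp\big(Ce^{2|\lambda|}k\log N\big).
\]
\item[(b)] Call a tiling \emph{good} if, on every lattice line of $\T_N$, the distances $\ell$ between consecutive marks satisfy $\sum\ell^6\le CN$. Then $\nu^N(\text{not good})\le\exp(-cN^{1/7})$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:loceq}
Suppose $\hat\rho\to\rho\in\Sigma$, and let $r^N$ be laws on $\mathcal X_N$ with relative entropy $H(r^N|\nu^N)=o(N^2)$. Then the translation averages of $r^N$ converge locally to $\nu_\rho$.
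\end{lemma}

\begin{proof}
The translation average has entropy at least $N^2(s(\rho)-o(1))$. By Shearer's inequality, its marginal on an $\ell\times\ell$ block has entropy at least $\ell^2(s(\rho)-o(1))$. Every limit point therefore has densities $\rho$ and specific entropy at least $s(\rho)$.
\end{proof}

\subsection{The limit flow}

A \emph{move} is a pair $e=(S,x)$, where $S$ is a lower set and $x$ is addable. Up to translation, moves are identified with the set $E$ of tilings in which a node can be added at the site $0$. For a local function $f$ of the tiling, put
\[
df(S,x)=\sum_{v\in\T}\big[f((S\cup\{x\})-v)-f(S-v)\big].
\]
Only finitely many terms are nonzero. The \emph{mobility} is given by the Green--Kubo formula in its variational form,
\begin{equation}\label{eq:mu}
\mu(\rho)=\inf_{f\text{ local}}\int_E(1+df)^2\,d\nu_\rho .
\end{equation}
The choice $f=0$ gives $\mu(\rho)\le\min_i\rho_i$. Corollary~\ref{cor:fd} shows that $\mu$ is positive and continuous.

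Call $p\in\R^3$ \emph{regular} if all its coordinates are nonzero. For such $p$, let $\sigma$ be its vector of signs, let $\rho_i=|p_i|/|p|_1$, and define
\begin{equation}\label{eq:A}
A(p)=\pi\mu(\rho)\sum_{i=1}^3\cot(\pi\rho_i)\,\tau_i\otimes\tau_i,\qquad\tau_i=\sigma_ie_i-\rho_i\sigma .
\end{equation}
The vectors $\tau_i$ span $p^\perp$ and sum to zero. The pairwise sums of the three cotangents are positive, and their pairwise products add up to one. Hence $A(p)p=0$ and $A(p)$ is positive definite on $p^\perp$. Also $A(-p)=A(p)$, and $A$ is bounded, since $|\pi\mu\cot(\pi\rho_i)|\le1$. The limit flow is
\begin{equation}\label{eq:MCF}\tag{MCF}
\partial_tu=\tr\big(A(\nabla u)D^2u\big).
\end{equation}
Viscosity solutions are defined as usual, with the upper and lower semicontinuous envelopes of the right hand side at non-regular gradients. Appendix~\ref{app:cont} shows that continuous initial data which are constant outside a compact set give a unique continuous solution with the same property on each bounded time interval.

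\begin{remark}
The Hessian of $s$ is $-\pi\sum_i\cot(\pi\rho_i)\,d\rho_i^2$ \cite{CKP}. Hence, at regular gradients, \eqref{eq:MCF} reads
\[
\partial_tu=\mu\,|\nabla u|_1\dvg\big(D\gamma(\nabla u)\big),\qquad\gamma(p)=-|p|_1s(\rho).
\]
This is mean curvature flow for an entropic surface tension. The density $|p|_1$ of the cut itself is linear on each octant and contributes no curvature there.
\end{remark}

\section{The mobility}\label{sec:mob}

A \emph{form} is a real function of moves. We extend it to removals by antisymmetry, and $\dvg\alpha(S)$ denotes the sum of $\alpha$ over all flips available in $S$. Translation invariant forms are functions on $E$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(E,\nu_\rho)$.

Two distinct addable nodes $x,y$ of $S$ span a \emph{square} $Q$, with vertices $S$, $S\cup\{x\}$, $S\cup\{x,y\}$, $S\cup\{y\}$. Let $\partial Q$ be the unit flow around $Q$, and let $\alpha(\partial Q)$ be the circulation of $\alpha$. A \emph{local cycle} is a form $\sum_Q\kappa(Q)\,\partial Q$, where $\kappa$ is translation invariant, local, and zero when $x$ and $y$ are far apart. The forms $df$ are called \emph{exact}.

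Since flips and translations preserve $\nu_\rho$, forms with zero circulations are orthogonal to local cycles. This applies to exact forms and to the constant form $1$. Thus
\begin{equation}\label{eq:hodge}
L^2(E,\nu_\rho)=\overline{\{\text{exact forms}\}}\oplus\overline{\{\text{local cycles}\}}\oplus\mathcal H,
\end{equation}
where $\mathcal H$ is defined as the orthogonal complement of the first two spaces.

\subsection{Three divergence free forms}

Fix $i$ and a move $(S,x)$. Let $a$ be the number of nodes $x,x+e_i,\dots$ that can be added to $S$ in succession. Let $b$ be the number of nodes $x-e_i,x-2e_i,\dots$ that can be removed from $S$ in succession. Put
\[
j_i(S,x)=a(b+1).
\]
This counts the additions of a segment of direction $e_i$ that use the given move. These are the long jumps of Luby, Randall, and Sinclair \cite{LRS}.

The flips along a segment slide one mark along a lattice line, so $a$ and $b+1$ are bounded by the two gaps next to that mark. In a good tiling, the available flips therefore satisfy
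\begin{equation}\label{eq:jbound}
\max|j_i|\le CN^{1/3},\qquad\sum|j_i|^3\le CN^2 .
\end{equation}
Each truncation $\min(j_i,K)$ is local. Lemmas~\ref{lem:torus} and~\ref{lem:loceq} then show that $\nu_\rho$-almost surely all gaps are finite, and that $\int_Ej_i^3\,d\nu_\rho\le C$, locally uniformly in $\rho$.

Because flips preserve $\nu_\rho$, the number $\langle j_i,1\rangle$ is the mean speed of growth when every addable segment of direction $e_i$ is added at rate one. Chhita and Ferrari \cite{CF} computed this speed:
\begin{equation}\label{eq:m}
\langle j_i,1\rangle=m_i:=\frac{\sin(\pi\rho_k)\sin(\pi\rho_l)}{\pi\sin(\pi\rho_i)},\qquad\{i,k,l\}=\{1,2,3\}.
\end{equation}
The next identity is a periodic version of an observation of Wilson \cite{Wi}. We state it for $i=3$.

\begin{lemma}\label{lem:wilson}
Let $G$ be a function on $\T_N$ that depends only on $n=x_1-x_2$. Then, on the torus,
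\[
\dvg(Gj_3)=\sum_{v\in\T_N}\big(G(n+1)-2G(n)+G(n-1)\big)h(v).
\]
In particular, each $j_i$ is orthogonal to all exact forms.
\end{lemma}

\begin{proof}
For $y\in\Z^2$, let $t(y)=\max\{z:(y,z)\in S\}$. The numbers of nodes that can be added and removed over $y$ are
\[
a=\min\{t(y-e_1),t(y-e_2)\}-t(y),\qquad b=t(y)-\max\{t(y+e_1),t(y+e_2)\}.
\]
This line contributes $G\,[a(b+1)-(a+1)b]=G\,(a-b)$ to the divergence. The minimum at $y$ and the maximum at $y-e_1-e_2$ involve the same two numbers. Summing $a-b$ over one period of the diagonal $y_1-y_2=n$ therefore gives $T_{n+1}-2T_n+T_{n-1}$ plus a constant. Here $T_n$ is the sum of $t$ over one period of that diagonal.

Up to constants, $T_n$ and $\sum_{v:\,x_1-x_2=n}h(v)$ both count the nodes of $S$ in the plane $x_1-x_2=n$, modulo periods. So the identity holds up to a constant. That constant is zero, because both sides have mean zero under $\nu^N$.

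Taking $G=1$ and summing by parts gives $\int_Ej_3\,df\,d\nu^N=0$. We pass to the limit using Lemma~\ref{lem:loceq} and \eqref{eq:jbound}.
\end{proof}

\subsection{A Bochner formula}

The following proof uses a combinatorial Bochner formula of the kind introduced by Forman \cite{Fo}. For lower sets, all its off-diagonal terms have the same sign.

\begin{theorem}\label{thm:dim}
The space $\mathcal H$ has dimension at most one.
\end{theorem}

\begin{proof}
For a local form $\alpha$, let $f$ be the contribution of the site $0$ to $\dvg\alpha$, and put
\[
\Delta_1\alpha=-df+\sum_Q\alpha(\partial Q)\,\partial Q .
\]
This is an exact form plus a local cycle. The pairing of the second term with $\alpha$ is a mean of squared circulations. For the first term, flip invariance gives
\[
\langle\alpha,-df\rangle=\sum_v\nu_\rho[f\,f(\cdot-v)]=\lim_{\ell\to\infty}\ell^{-2}\,\nu_\rho\Big[\Big(\sum_{v\in[1,\ell]^2}f(\cdot-v)\Big)^2\Big],
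\]
where the middle sum has finitely many nonzero terms. Hence $\langle\alpha,\Delta_1\alpha\rangle\ge0$.

Write $e'\parallel e$ if the two moves are opposite sides of a square. Write $e'\sim e$ if they are $(S,x)$ and $(S\cup\{x\},x+e_i)$, in some order. We claim that
\begin{equation}\label{eq:bochner}
\Delta_1\alpha(e)=\sum_{e'\parallel e}\big(\alpha(e)-\alpha(e')\big)+2\alpha(e)-\sum_{e'\sim e}\alpha(e').
\end{equation}
Indeed, for $e=(S,x)$, the value $-df(e)$ is $\dvg\alpha(S)-\dvg\alpha(S\cup\{x\})$, computed term by term. The node $x$ contributes $2\alpha(e)$. Any other node that can be flipped in both $S$ and $S\cup\{x\}$ spans a square with $e$. Its contribution and the circulation of that square add up to $\alpha(e)-\alpha(e')$, with $e'\parallel e$. The remaining nodes are the $x+e_i$ that become addable and the $x-e_i$ that cease to be removable. They give the last sum.

The first sum in \eqref{eq:bochner} is minus the generator of a reversible finite range particle system on $E$. Local functions are a core for this generator in $C(E)$ \cite[Theorem I.3.9]{Lig}, and hence in $L^2$. Let $\mathcal E$ be its Dirichlet form. The last sum defines a bounded, symmetric, positivity preserving operator $B$. So $\Delta_1$ is essentially self-adjoint, its closure is nonnegative, and $\mathcal H$ lies in the kernel of the closure.

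Let $\omega\in\mathcal H$. Replacing $\omega$ by $|\omega|$ does not increase the quadratic form of $\Delta_1$, so the positive part $\omega_+$ is also in the kernel. Testing with $\phi=(1-\omega_+/\delta)_+$ gives
\[
-\mathcal E(\omega_+,\phi)+\langle B\omega_+,\phi\rangle=2\langle\omega_+,\phi\rangle\le2\delta .
\]
All the integrands on the left are nonnegative. Letting $\delta\to0$, we find that almost surely $\omega_+(e)=0$ implies $\omega_+(e')=0$ whenever $e'\parallel e$ or $e'\sim e$.

Now fix a typical $S$, and consider all lower sets that differ from it in finitely many nodes. Since all gaps are finite, $x-ne_i\in S$ and $x+ne_i\notin S$ for large $n$. Hence $\{y\le x\}\setminus S$ and $\{y\ge x\}\cap S$ are finite for every $x$. Two moves $(S',x)$ and $(S'',x)$ are joined to $(S'\cap S'',x)$ by chains of parallel moves, obtained by removing nodes one at a time. Furthermore, $x$ and then $x+e_i$ can be added to the lower set
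\[
\big(S\setminus\{y\ge x\}\big)\cup\big(\{y\le x+e_i\}\setminus\{x,x+e_i\}\big).
\]
So the relations $\parallel$ and $\sim$ connect all these moves, and $\omega$ is positive on all of them or on none. By ergodicity, $\omega>0$ almost everywhere or $\omega\le0$ almost everywhere. The map $\omega\mapsto\langle\omega,1\rangle$ is therefore injective on $\mathcal H$.
\end{proof}

\begin{corol}\label{cor:fd}
The mobility is positive and continuous on $\Sigma$. For every $i$ and $\delta>0$ there are a local function $f$ and a local cycle $\xi$ such that
\[
\Big\|1+df-\frac{\mu}{m_i}j_i-\xi\Big\|\le\delta .
\]
\end{corol}

\begin{proof}
Let $P$ be the projection onto $\mathcal H$. In \eqref{eq:hodge}, the form $1$ has no cycle component and $j_i$ has no exact component. Hence $\mu=\|P1\|^2$ and $\langle Pj_i,P1\rangle=m_i>0$. So $\mu>0$, and Theorem~\ref{thm:dim} gives $Pj_i=(m_i/\mu)P1$. This proves the approximation.

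It also gives $m_i^2/\mu=\inf_\xi\|j_i+\xi\|^2$. By this formula and \eqref{eq:mu}, both $1/\mu$ and $\mu$ are infima of continuous functions of $\rho$. Both are thus upper semicontinuous.
\end{proof}

\section{Tilted interfaces}\label{sec:tilt}

In this section we steer a periodic interface along a prescribed profile by a weak force. Where the force points upward, this interface will be a barrier for graph cut descent.

Fix $\rho^0\in\Sigma$. We evaluate $\mu$, $m_i$, and the inner product of forms at $\rho^0$. We consider functions of $y\in\R^3$ that are invariant under $\Z^3+\R\one$, with the normalized $L^2$ product $(\cdot,\cdot)$ and norm $|\cdot|_2$, and put
\[
\cA=\pi\sum_i\cot(\pi\rho^0_i)\,\partial_i^2 .
\]
An \emph{$i$-wave} is a function $G$ of $y_k-y_l$ alone, where $\{i,k,l\}=\{1,2,3\}$. By \eqref{eq:m}, it satisfies $\cA G=G''/m_i$.

Let $\varphi(t,y)$, for $t\in[0,2]$, be a sum of three smooth time-dependent waves that vanish for $t$ near $0$ and $2$. Set
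\[
g=\varphi+\mu^{-1}\partial_t\varphi-\cA\varphi,\qquad M=N^{1/20},\qquad\e=M/N^2 .
\]
Take $\rho$ near $\rho^0$ and $\hat\rho$ as in Lemma~\ref{lem:torus}. For lower sets with tiling in $\mathcal X_N$ and height $h$ relative to $\hat\rho$, define
\[
b_t(v)=g(t,v/N)-\frac{h(v)}M,\qquad U_t(h)=\frac{M^2}{2N^2}\sum_{v\in\T_N}b_t(v)^2 .
\]
The \emph{driven process} performs each flip $e:h\to h'$ on the torus at rate $N^2c_t(e)$, where
\begin{equation}\label{eq:rate}
c_t(e)=\frac2{1+e^{U_t(h')-U_t(h)}}=1\pm\frac\e2b_t(v)+O\big(N^{-2}+\e^2b_t(v)^2\big).
\end{equation}
Here $v$ is the site of the flip, and the upper sign is for additions.

The rate of an addition is an increasing function of $Mg-h$ at its site, and the rate of a removal is a decreasing one. We realize the process with independent marked Poisson processes of attempted additions and removals. Then $h_t$ is increasing in the initial state, in the target $Mg$, and in the attempted additions. It is decreasing in the attempted removals.

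\begin{theorem}\label{thm:meso}
Let $h^\flat$ be the driven process started from $\{x:\hat\rho\cdot x\le0\}$. For every $\eta>0$ there is $\delta>0$ such that, if $|\rho-\rho^0|<\delta$ and $N>1/\delta$, then
\[
\mathbb P\Big(\sup_{t\le2,\;v\in\T_N}\big|h^\flat_t(v)/M-\varphi(t,v/N)\big|>\eta\Big)\le\exp\big(-(\log N)^{6/5}\big).
\]
\end{theorem}

For the rest of the section we work along a sequence with $N\to\infty$ and $\rho\to\rho^0$.

\subsection{Entropy estimates}

Let $\mathsf Q$ be the law of the driven process $h$ with the following initial state. Its tiling has law $\nu^N$, conditioned on $\max h-\min h\le\log^2N$, and $h(0)\in(-1,0]$. By Lemma~\ref{lem:torus}(a), the conditioning event has probability at least $1/2$. Comparison with vertical translates gives
\begin{equation}\label{eq:sandwich}
|h_t-h_t^\flat|\le C\log^2N\qquad\text{for all }t.
\end{equation}
For an event $\mathcal B$ of positive probability, let $\mathsf R=\mathsf Q(\cdot\,|\,\mathcal B)$ and $\Lambda=-\log\mathsf Q(\mathcal B)$. Let $r_t$ be the $\mathsf R$-law of the tiling at time $t$, and put $W_t=\int_0^t(\partial_sU_s)(h_s)\,ds$. For a time-dependent form $\theta$ on the torus, define
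\[
I(\theta)=\E_{\mathsf R}\sum_{\text{jumps}}\theta,\qquad
D(\theta)=N^2\,\E_{\mathsf R}\int_0^2\sum_ec_t\theta_t\,dt,\qquad
V(\theta)=\frac{N^2}2\,\E_{\mathsf R}\int_0^2\sum_e\theta_t^2\,dt,
\]
where $e$ runs over the flips available in $h_t$. We call $\theta$ \emph{admissible} if $\sup|\theta|=O(N^{-3/2})$ and $V(\theta)=O(M^2)$.

\begin{lemma}\label{lem:entropy}
For all $t\le2$ and $\mathcal Y\subset\mathcal X_N$,
\begin{gather}
H(r_t|\nu^N)+\E_{\mathsf R}U_t\le C(M^2+\Lambda),\label{eq:H}\\
\mathsf Q(\text{the tiling at time $t$ is in }\mathcal Y)\le e^{M^2}\nu^N(\mathcal Y)^{c}.\label{eq:transfer}
\end{gather}
If $\Lambda=o(M^2)$ and $\theta$ is admissible, then
\begin{equation}\label{eq:ID}
I(\theta)=D(\theta)+o(M^2),\qquad2I(\theta)\le V(\theta)+\E_{\mathsf R}W_2+o(M^2).
\end{equation}
\end{lemma}

\begin{proof}
We use time reversal, as in \cite{Cr}. The sum of $e^{-U_t/2}$ over the vertical translates of a state is bounded. So $\hat q(h)=C^{-1}r_t(h)e^{-U_t(h)/2}$ has total mass at most one. Let $\hat{\mathsf Q}$ be the measure on paths obtained by running the same rates backward from time $t$, starting from $\hat q$. If $q_0$ is the initial law under $\mathsf Q$, detailed balance gives
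\[
\frac{d\hat{\mathsf Q}}{d\mathsf Q}=\frac{\hat q(h_t)}{q_0(h_0)}\exp\big(U_t(h_t)-U_0(h_0)-W_t\big)
\]
on the paths charged by $\mathsf Q$. Here $q_0\le2/|\mathcal X_N|$ and $U_0(h_0)\le C\log^4N$.

By Jensen's inequality, $\E_{\mathsf R}\log Z\le\Lambda$ whenever $Z\ge0$ and $\E_{\mathsf Q}Z\le1$. Hence every path functional $X$ with $\int e^X\,d\hat{\mathsf Q}\le1$ satisfies
\begin{equation}\label{eq:master}
\E_{\mathsf R}X+H(r_t|\nu^N)+\tfrac12\E_{\mathsf R}U_t\le\E_{\mathsf R}W_t+\Lambda+C\log^4N .
\end{equation}
Take $X=0$. Since $|\partial_sU_s|\le CM^2+U_s$, Gronwall's lemma gives \eqref{eq:H}. If $\mathcal B$ is the event in \eqref{eq:transfer}, then $H(r_t|\nu^N)\ge-\log\nu^N(\mathcal Y)$, so \eqref{eq:transfer} follows from \eqref{eq:H}.

Now let $\Lambda=o(M^2)$ and $F=N^2\int_0^2\sum_ec_t(e^{\theta_t}-1)\,dt$. We have $|c_t-1|\le\e|b_t|+N^{-2}$ and $|\theta|\le CN^{-3/2}$. Taylor expansion and \eqref{eq:H} then give
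\[
\E_{\mathsf R}F=D(\theta)+V(\theta)+o(1).
\]
The exponential martingale shows that $\exp(\sum_{\text{jumps}}\theta-F)$ has $\mathsf Q$-mean one. Hence $I(\theta)-D(\theta)\le V(\theta)+o(M^2)$. Applying this to $\pm s\theta$, with $s$ arbitrarily small, proves the first part of \eqref{eq:ID}.

For the backward process, the same martingale allows $X=-\sum_{\text{jumps}}\theta-F$ in \eqref{eq:master} with $t=2$. Thus $-I(\theta)-D(\theta)\le V(\theta)+\E_{\mathsf R}W_2+o(M^2)$. Replacing $\theta$ by $-\theta$ proves the second part.
\end{proof}

Since $\E_{\mathsf R}W_2\le CM^2$, applying \eqref{eq:ID} to multiples of an admissible $\theta$ gives
\begin{equation}\label{eq:IV}
\limsup M^{-2}|I(\theta)|\le C\limsup\big(M^{-2}V(\theta)\big)^{1/2}.
\end{equation}

\subsection{The mean profile}

\begin{lemma}\label{lem:mean}
If $\Lambda=o(M^2)$, then $\E_{\mathsf R}h_t/M$, viewed as a step function of $v/N$, converges to $\varphi(t,\cdot)$ weakly in $L^2$, uniformly in $t$.
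\end{lemma}

\begin{proof}
These functions are bounded in $L^2$ by \eqref{eq:H}. Applying \eqref{eq:IV} to $\theta=\e G(v/N)1_{[t',t'']}(t)$, with $G$ smooth, shows that they are asymptotically equicontinuous in the weak topology. Along a subsequence they therefore converge, in the stated sense, to some $w$ with $w(0)=0$. For smooth $G(t,y)$,
\[
M^{-2}I(\e G)\to J(G):=(G(2),w(2))-\int_0^2(\partial_tG,w)\,dt,\qquad
M^{-2}\E_{\mathsf R}W_2\to\int_0^2(g-w,\partial_tg)\,dt .
\]

\emph{Step 1: averaging.} Let $\alpha$ be a linear combination of local forms and the $j_i$. On the torus we replace $j_i$ by $\min(j_i,N^{2/5})$, so that $|\e G\alpha|\le CN^{-3/2}$. By \eqref{eq:jbound}, this changes nothing at good tilings. By \eqref{eq:transfer}, the other tilings have $\mathsf R$-probability at most $\exp(-N^{1/8})$ at each time, so they are negligible. We claim that
\begin{align}
M^{-2}V(\e G\alpha)&\to\|\alpha\|^2\int_0^2|G|_2^2\,dt,\label{eq:V}\\
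M^{-2}\Big(D(\e G\alpha)-N^2\,\E_{\mathsf R}\int_0^2\dvg(\e G\alpha)\,dt\Big)&\to\langle\alpha,1\rangle\int_0^2(G,g-w)\,dt.\label{eq:D}
\end{align}
Let $\alpha^\circ(v)$ be half the value of $\alpha$ on the move that is done or undone by the flip at $v$, and zero if there is no flip at $v$. Its $\nu_{\rho^0}$-mean is $\langle\alpha,1\rangle$. By \eqref{eq:rate}, the left side of \eqref{eq:D} equals
\[
\E_{\mathsf R}\int_0^2N^{-2}\sum_vG\,b_t\,\alpha^\circ\,dt+o(1).
\]
The function $b_t$ is bounded in mean square and changes by $O(1/M)$ between neighbors. So we may replace $\alpha^\circ$ by its average over an $\ell\times\ell$ block. By \eqref{eq:H}, Lemma~\ref{lem:loceq}, \eqref{eq:jbound}, and the ergodic theorem, this average tends to $\langle\alpha,1\rangle$ in mean square, as $N\to\infty$ and then $\ell\to\infty$. This proves \eqref{eq:D}. The same argument for $(\alpha^2)^\circ$, with convergence in mean, proves \eqref{eq:V}.

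\emph{Step 2: exact forms and cycles.} The form $\e G\,df$ differs by $O(\e/N)$ from the increment of the function $\e\sum_vG(t,v/N)f(S-v)$. This function and its time derivative are $O(M)$. Telescoping and \eqref{eq:IV} give $I(\e G\,df)=o(M^2)$.

For a local cycle $\xi$, the form $\e G\xi$ differs by $O(\e/N)$ from a form with zero divergence, obtained by evaluating $G$ at one site of each square. Since $\langle\xi,1\rangle=0$, the relations \eqref{eq:ID}, \eqref{eq:IV}, and \eqref{eq:D} give $I(\e G\xi)=o(M^2)$.

\emph{Step 3: waves.} Let $G$ be an $i$-wave. By \eqref{eq:ID}, \eqref{eq:D}, and Lemma~\ref{lem:wilson},
\[
M^{-2}I(\e Gj_i)\to\int_0^2\big[(G'',w)+m_i(G,g-w)\big]\,dt .
\]
Now use Corollary~\ref{cor:fd}, Step 2, \eqref{eq:IV}, and \eqref{eq:V}, and let $\delta\to0$. We obtain
\[
J(G)=\mu\int_0^2\big[(\cA G,w)+(G,g-w)\big]\,dt .
\]
For each Fourier mode that is a wave, this is a linear ordinary differential equation with zero initial value. By the choice of $g$, the corresponding mode of $\varphi$ solves the same equation. Hence $w-\varphi$ is orthogonal to all waves at all times.

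\emph{Step 4: the other modes.} Use the second part of \eqref{eq:ID} with $\theta=\e G(1+df)$, where $G$ is any smooth function, and take the infimum over $f$. This gives
\[
2J(G)-\mu\int_0^2|G|_2^2\,dt\le\int_0^2(g-w,\partial_tg)\,dt .
\]
Since $\partial_tg$ is a sum of waves, we may replace $w$ by $\varphi$ on the right. As $\varphi$ vanishes near both endpoints, that integral equals $\int(g-\varphi,\partial_t\varphi)=\mu^{-1}\int|\partial_t\varphi|_2^2$. Taking the supremum over $G$ yields $\int|\partial_tw|_2^2\le\int|\partial_t\varphi|_2^2$. By Step 3, $\partial_t(w-\varphi)$ is orthogonal to $\partial_t\varphi$, so it vanishes. Hence $w=\varphi$.
\end{proof}

\subsection{From averages to pointwise bounds}

\begin{proof}[Proof of Theorem~\ref{thm:meso}]
It suffices to bound the probability of a deviation at a single point $(t,v)$ by $p_N=\exp(-(\log N)^{5/4})$. Indeed, we can then take a union bound over sites and over $t\in N^{-2}\mathbb N$. Between two such times, the number of attempts at a site is Poisson with bounded mean.

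Suppose then that, along a sequence, there are $(t,v)$ with
\[
\mathbb P\big(h^\flat_t(v)/M>\varphi(t,v/N)+\eta\big)\ge p_N/2 .
\]
Deviations of the other sign are treated in the same way. Fix a small $\gamma>0$ and put
\[
k=\lfloor M(\log N)^{-3/4}\rfloor,\qquad\ell=\lfloor\gamma N/k\rfloor .
\]
Consider the grid of $k^2$ sites $v+z$, where $z=\ell(ae_1+a'e_2)$ and $0\le a,a'<k$. Represent $z$ in $\Z^3$ so that $-C\gamma M-1\le\hat\rho\cdot z\le-C\gamma M$. For a suitable $C$, the translate of $h^\flat$ by $z$ is a driven process with a lower initial state and a lower target. So $h^\flat_t(v+z)$ stochastically dominates $h^\flat_t(v)+\hat\rho\cdot z$.

We now apply the Harris inequality for Poisson processes \cite[Theorem 20.4]{LP} and \eqref{eq:sandwich}. For small $\gamma$, they show that $h_t/M>\varphi(t,v/N)+3\eta/4$ on the whole grid, with $\mathsf Q$-probability at least
\[
(p_N/2)^{k^2}=e^{-o(M^2)} .
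\]

Next consider the event that, for all $v'\in\T_N$, $i\in\{1,2\}$, and $0\le n<\ell$,
\begin{equation}\label{eq:smooth}
\Big|\sum_{0\le a<k}\big[h(v'+(a\ell+n)e_i)-h(v'+a\ell e_i)\big]\Big|\le\eta Mk/8 .
\end{equation}
By \eqref{eq:incr} and Lemma~\ref{lem:torus}(a) with $\lambda=\pm\frac14\log M$, it fails with $\nu^N$-probability at most $\exp(-cM^2(\log N)^{1/4})$. By \eqref{eq:transfer}, a bound of the same form holds for $h_t$ under $\mathsf Q$.

When \eqref{eq:smooth} holds, the average of $h_t$ over the grid is within $\eta M/4$ of its average over the block $v+[0,k\ell)e_1+[0,k\ell)e_2$. Let $\mathcal B$ be the event that the block average of $h_t/M$ is at least $\varphi(t,v/N)+\eta/2$. We have shown that $\mathsf Q(\mathcal B)\ge e^{-o(M^2)}$. By Lemma~\ref{lem:mean}, the $\mathsf R$-mean of the block average is at most $\varphi(t,v/N)+C\gamma+o(1)$. For small $\gamma$ this contradicts the definition of $\mathcal B$.
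\end{proof}

\section{Faces and edges}\label{sec:edge}

We return to graph cut descent and control its irreversible moves. The basic estimate concerns a box that stands on a floor. For symmetry, shift the lattice so that $x_1$ and $x_2$ are half-integers. Given integers $n_1,n_2,n_3\in[L/100,100L]$, let
\[
\mathcal B=\{|x_1|<n_1,\ |x_2|<n_2,\ 1\le x_3\le n_3\},\qquad\mathcal F=\{|x_1|<n_1,\ |x_2|<n_2,\ x_3=0\}.
\]

\begin{lemma}\label{lem:box}
There are $c,s_0>0$ such that the following holds for each fixed $s\in(0,s_0]$, with $d=e^{-c/s}L$. Suppose $S_0\supset\mathcal B\cup\mathcal F$, and let $\sigma$ be the first time a node of $\mathcal F$ leaves $S$. Then w.o.p., uniformly in $n_1,n_2,n_3$,
\[
S_t\supset\{x\in\mathcal B:|x_1|=\tfrac12,\ |x_2|<n_2-d,\ x_3\le n_3-d\}\qquad\text{for all }t\le\min(sL^2,\sigma).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a smaller process.} The \emph{seam} consists of the nodes with $|x_1|=\frac12$ or $|x_2|=\frac12$. Each node has three \emph{outward} neighbors, obtained by increasing $|x_1|$, $|x_2|$, or $x_3$. Its other three neighbors are \emph{inward}.

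We define a process $Y_t$ with $Y_0=\mathcal B$. Its horizontal levels decrease with $x_3$. Each nonempty level is a rectangle, its \emph{frame}, minus four Young diagrams that sit at the corners and do not meet the seam. A node of $Y$ is \emph{exposed} if it has no outward neighbor in $Y$. Put $m=\lfloor L/1000\rfloor$. The transitions are as follows.
\begin{itemize}
\item An exposed node off the seam is removed when its out-clock rings.
\item A node of $\mathcal B\setminus Y$ off the seam, with all inward neighbors in $Y\cup\mathcal F$, is added when its in-clock rings.
\item An exposed node on the seam lies on a side of its frame. When its out-clock rings, that whole side is removed from the level and from the frame. If this is the $m$-th removal on that side, the whole level and its frame are removed. We call this transition a \emph{trim}.
\end{itemize}
Trims keep the levels nested, because the node above an exposed seam node has already been trimmed away. Each node of $Y$ has three inward neighbors in $Y\cup\mathcal F$, and a fourth neighbor in $Y$ unless it is exposed. Induction over the clock rings gives $Y_t\subset S_t$ for $t\le\sigma$.

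\emph{Step 2: the law is increasing.} Let $\mathcal N_t$ be the number of trims up to time $t$. The \emph{class} of a state consists of its frames and the value of $\mathcal N$. Let $p_t(Y)$ be the probability of the state $Y$ in a given class. We claim that $p_t$ is increasing with respect to inclusion. This adapts an idea from the censoring inequality of Peres and Winkler \cite{PW} to irreversible transitions.

Within a class,
\[
\partial_tp=\mathcal Lp-\beta p+\iota .
\]
Here $\mathcal L$ is the symmetric, order preserving generator of the first two transitions, $\beta$ is the number of exposed seam nodes, and $\iota$ is the inflow through trims. Since $\beta$ is decreasing, the Trotter formula shows that $e^{t(\mathcal L-\beta)}$ preserves nonnegative increasing functions. The initial datum is increasing. By induction on $\mathcal N$, it suffices to show that $\iota$ is increasing.

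Fix a previous class and a node $x$ that triggers a trim into the present class. Let $Y'\subset Y''$ be in the present class. Suppose the trim sends $Y'\cup P$ to $Y'$, where $P$ is the removed set. Then $Y''\cup P$ lies in the same previous class, $x$ is exposed in it, and the trim sends it to $Y''$. By induction $p_t(Y''\cup P)\ge p_t(Y'\cup P)$. Summing over $P$, $x$, and the previous class proves the claim.

\emph{Step 3: a weighted loss.} Let $\theta=K/m$, where $K$ will depend only on $s$, and put $\kappa=2\cosh\theta-2$. Give the node $x$ the weight $G=\cosh(\theta n)$, where $n=(n_1-|x_1|)-(n_2-|x_2|)$. Define
\[
Z=a_0\mathcal N+\sum_{x\text{ in a frame},\ x\notin Y}G(x),\qquad a_0=m\cosh(7K).
\]
Just before a trim, the half-row next to the exposed node is missing from $Y$. It contains $m$ nodes with $|n|\ge7m$, and these leave the frame. So trims do not increase $Z$.

Let $\Psi=e^{\gamma Z}$, with $0<\gamma\le L^{-5/2}$. Fix a vertical line off the seam. The states of a class that agree off this line form a chain $Y^0\subset\dots\subset Y^k$. Along the chain $p$ increases and $\Psi$ decreases. Its contribution to $\frac d{dt}\E\Psi$ is therefore
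\[
\sum_{l=1}^k(p_l-p_{l-1})(\Psi_{l-1}-\Psi_l)\le\frac2{k+1}\sum_{l<l'}(p_{l'}-p_l)(\Psi_l-\Psi_{l'})=2\sum_lp_l(\bar\Psi-\Psi_l),
\]
where $\bar\Psi$ is the mean of $\Psi$ over the chain. The inequality holds because each step of the chain lies between at least $k$ pairs $l<l'$. At $Y^l$, we can add $a=k-l$ nodes on the line or remove $b=l$ nodes. Taylor expansion gives
\[
2(\bar\Psi-\Psi_l)\le\Psi_l\big(\gamma G\,(b-a)+C\gamma^2G^2k^2\big).
\]

The number $b$ counts the levels in which the line passes through an addable cell of a corner diagram. The number $a$ counts those in which it passes through a removable cell. For a diagram $\lambda$ whose corner cell has $n=n_0$, induction on the number of cells gives
\[
\sum_{\text{addable}}G-\sum_{\text{removable}}G=G(n_0)+\sum_\lambda\big(G(n+1)-2G(n)+G(n-1)\big)=G(n_0)+\kappa\sum_\lambda G .
\]
Here $|n_0|\le m$, and omitting addable cells on the seam only lowers the left side. Hence
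\[
\sum_{\text{lines}}G\,(b-a)\le b_0+\kappa Z,\qquad b_0=4n_3\cosh K .
\]
Each level has $O(L)$ addable or removable cells, so $\sum_{\text{lines}}G^2k^2\le C_KL^3$.

\emph{Step 4: conclusion.} Take $\gamma=L^{-5/2}e^{-\kappa t}$. The derivative of $\gamma$ cancels the term $\kappa Z$, and we obtain
\[
\frac d{dt}\E\Psi\le\big(L^{-5/2}b_0+C_KL^{-2}\big)\E\Psi .
\]
At $t=sL^2$, Markov's inequality gives $Z\le2b_0te^{\kappa t}$, except with probability $C_K\exp(-cs\sqrt L)$. On this event $\mathcal N_t\le CL^2\exp(-6K+C_1K^2s)$. Choose $K=c/s$ with $c=3/C_1$. For small $s$, we get $\mathcal N_t\le CL^2e^{-3c/s}<d^2$, and also $d<m$.

If a node of the set in the statement has left $Y$, then at least $d$ levels have each been trimmed at least $d$ times. This would give $\mathcal N_t\ge d^2$.
\end{proof}

\begin{theorem}\label{thm:cube}
There are $c,s_1>0$ such that, for each fixed $s\in(0,s_1]$, the following hold w.o.p.\ for all $t\le sL^2$. All sets are intersected with $\Z^3$.
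\begin{enumerate}
\item[(a)] If $S_0\supset[-2L,2L]^3$, then $S_t\supset\{|x|\le L\}$.
\item[(b)] If $S_0\supset[0,L]^3$, then $S_t\supset[3e^{-c/s}L,\,0.8L]^2\times[0.3L,\,0.7L]$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Take a node $x$ of the ball. By symmetry, assume $x_3\ge\max(|x_1|,|x_2|)$. Consider the floor at height $-1$ that is a square of half-side $\lfloor L/10\rfloor$, centered under $x-(\frac12,\frac12,0)$. It lies in the ball, since $\sqrt{2/3}+\sqrt2/10<1$. The box of height $\lfloor2L\rfloor$ on this floor lies in $S_0$. By Lemma~\ref{lem:box}, w.o.p.\ $x$ is not the first node of the ball to leave $S$ before time $sL^2$. A union bound over $x$ proves (a).

(b) We apply Lemma~\ref{lem:box} to polynomially many boxes, and omit integer parts. By (a), at scale $L/20$, the cube $[0.1L,0.9L]^3$ stays in $S$.

Next use square floors of half-side $L/20$ in the plane $x_2=0.9L$, with boxes that extend to $x_2=0$. They show that $[0.2L,0.8L]\times[d,0.9L]\times[0.2L,0.8L]$ stays in $S$.

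Finally use the floors $\{0.8L\}\times[d,0.9L]\times[z-L/20,z+L/20]$, for $z\in[0.3L,0.7L]$, with boxes that extend to $x_1=0$. The lemma, applied to the section $x_3=z$, shows that $[d,0.8L]\times[2d,0.8L]\times\{z\}$ stays in $S$.
\end{proof}

\section{Convergence to mean curvature flow}\label{sec:conv}

\subsection{The scaling limit}

\begin{theorem}\label{thm:main}
Let $u_0\in C(\R^3)$ be a negative constant outside a compact set, and let $u$ be the viscosity solution of \eqref{eq:MCF} with $u(0,\cdot)=u_0$. For each $L$, let $S^L_t$ be graph cut descent. Suppose that, for every $\delta>0$ and all large $L$, the inclusions
\begin{equation}\label{eq:main}
\{x\in\Z^3:u(t,x/L)\ge\delta\}\subset S^L_{L^2t}\subset\{x\in\Z^3:u(t,x/L)>-\delta\}
\end{equation}
hold at $t=0$. Then, for all $\delta,T>0$, w.o.p.\ they hold for all $t\in[0,T]$.
\end{theorem}

Every bounded open set is $\{u_0>0\}$ for such a function $u_0$. If $\{u(t,\cdot)=0\}$ has measure zero, the theorem says that the rescaled set converges in measure to $\{u(t,\cdot)>0\}$.

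At non-regular gradients the proof uses only very flat test functions, in the spirit of \cite{IS}. Let $\Theta(z)=z_1^4+z_2^4+z_3^4$.

\begin{definition}\label{def:weak}
An upper semicontinuous function $\chi$ is a \emph{weak subsolution} if the following hold at every point $(t_0,x_0)$ with $t_0>0$.
\begin{enumerate}
\item[(V1)] If $\Phi$ is smooth, $\chi-\Phi$ has a local maximum there, and $\nabla\Phi$ is regular there, then $\partial_t\Phi\le\tr(A(\nabla\Phi)D^2\Phi)$ at that point.
\item[(V2)] If $\chi-\lambda\Theta(x-y)-\beta(t)$ has a local maximum there, where $\lambda>0$, $\beta$ is smooth, and $x_0-y$ is not regular, then $\beta'(t_0)\le0$.
\end{enumerate}
\end{definition}

Lemma~\ref{lem:comp} shows that weak subsolutions obey a comparison principle.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call $(t,x)$ \emph{occupied} if $Lx\in S^L_{L^2t}$. Call a point of $[0,\infty)\times\R^3$ \emph{vacant} if it has a neighborhood that w.o.p.\ contains no occupied point. Let $\Gamma$ be the deterministic closed set of points that are not vacant. A compact set disjoint from $\Gamma$ w.o.p.\ contains no occupied point.

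Put $\chi=0$ on $\Gamma$ and $\chi=-\sup|u_0|$ elsewhere. Theorem~\ref{thm:cube}(a), applied to $S^c$, shows that $(0,x)$ is vacant when $u_0(x)<0$. So $\chi(0,\cdot)\le u_0$. Since $S$ stays in a box, $\chi$ is constant for large $|x|$.

We show below that $\chi$ is a weak subsolution. Lemma~\ref{lem:comp} then gives $\chi\le u$, that is, $\Gamma\subset\{u\ge0\}$. This proves the second inclusion in \eqref{eq:main}. The first follows from the same argument for $S^c$ and $-u$.

\emph{Proof of (V2).} If $(t_0,x_0)\notin\Gamma$, then $\chi$ is locally constant and $\beta'(t_0)=0$. Suppose that $(t_0,x_0)\in\Gamma$ and $\beta'(t_0)>0$. By symmetry, assume that $z=x_0-y$ has $z_3=0$ and $z_1,z_2\le0$.

For small $r$, the maximum property shows that $(t_0-r^4,x)$ is vacant if $x$ is near $x_0$ and $\Theta(x-y)\le\Theta(z)+cr^4$. For a small $\kappa>0$, independent of $r$, these points include the cube
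\[
x_0+[-\kappa r^4,\kappa r-\kappa r^4]^2\times[-\kappa r/2,\kappa r/2].
\]
Apply Theorem~\ref{thm:cube}(b) to $S^c$, from time $L^2(t_0-r^4)$, with side length $\kappa rL$ and $s=2r^2/\kappa^2$. For small $r$ we have $3e^{-c/s}\kappa r<\kappa r^4$. So w.o.p.\ a neighborhood of $x_0$ stays unoccupied until time $t_0+r^4$. This contradicts $(t_0,x_0)\in\Gamma$.

\emph{Proof of (V1).} Since $\nabla\Phi\ne0$, we have $(t_0,x_0)\in\Gamma$, and locally $\Gamma\subset\{\Phi\ge\Phi(t_0,x_0)\}$. After reflections, $-\nabla\Phi$ has positive coordinates. By the implicit function theorem, this superlevel set is locally $\{\psi\le0\}$, where $\psi$ is smooth and $\psi(t,x+a\one)=\psi(t,x)+a$.

Put $\rho^0=\nabla\psi(t_0,x_0)\in\Sigma$ and use the notation of Section~\ref{sec:tilt}. Suppose that (V1) fails. Since $A(p)p=0$, this means that
\[
\partial_t\psi<\mu\cA\psi\quad\text{at }(t_0,x_0).
\]
Let $|y|_*$ be the distance from $y$ to $\R\one$. After subtracting $(t-t_0)^2+|x-x_0|_*^4$ from $\psi$, we may assume that $\psi<0$ on $\Gamma$ near $(t_0,x_0)$, except at that point.

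We first choose a barrier. With derivatives taken at $(t_0,x_0)$, let
\[
q(s,y)=-s\,\partial_t\psi-\tfrac12\,y\cdot D^2\psi\,y,\qquad\mathcal Z=\{|y|_*\le\tfrac1{10},\ -\tfrac1{100}\le s\le0\}.
\]
Every quadratic form on $\R^3/\R\one$ is a combination of the three forms $(y_k-y_l)^2$. So, for $\beta>0$ and $\eta=\beta/1000$, there is a profile $\varphi$ as in Section~\ref{sec:tilt} with
\[
\varphi(1+s,y)=q(s,y)+\beta(|y|_*^2-s)-3\eta\quad\text{near }\mathcal Z .
\]
Fix $\beta$ so small that $\mu^{-1}\partial_t\varphi-\cA\varphi$ equals a constant $a_1>0$ there. We have $\varphi(1,0)=-3\eta$, and $\varphi\ge q+2\eta$ near the bottom and the lateral boundary of $\mathcal Z$. We will use Theorem~\ref{thm:meso} with accuracy $\min(\eta,a_1/2)$.

Let $\mathcal C$ be a closed space-time ball around $(t_0,x_0)$. Take it so small that Theorem~\ref{thm:meso} applies to all slopes $\nabla\psi$ on $\mathcal C$, and that $\partial_t\psi$ and $D^2\psi$ vary by less than $\eta/4$ on $\mathcal C$. There is $\delta>0$ such that $\psi<-\delta$ on the part of $\Gamma\cap\mathcal C$ outside the open concentric ball of half the radius. So w.o.p.\ every occupied point of $\mathcal C\cap\{\psi\ge-\delta\}$ lies in this smaller ball. We show that w.o.p.\ there is no such point at all. This makes $(t_0,x_0)$ vacant, which is a contradiction.

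If there is such a point, there is an earliest one, given by a node $x_1$ at an unscaled time $t_1\in[n-1,n]$, with $n\in\mathbb N$. There are polynomially many pairs $(n,x_1)$, so it suffices to exclude each of them w.o.p., uniformly. Fix a pair, put $\rho=\nabla\psi(n/L^2,x_1/L)$, and translate so that $x_1=0$. Let $N=\lfloor L^{20/39}\rfloor$, so that $N^2/L=(1+o(1))M$.

Before time $t_1$, all occupied points of $\mathcal C$ have a smaller value of $\psi$ than the earliest point. By Taylor's formula and $|\hat\rho-\rho|N=o(M)$, this gives
\begin{equation}\label{eq:below}
\hat\rho\cdot x\le M\big(q(s,x/N)+\eta\big)\qquad\text{for }x\in S_t,\quad t=n+N^2s<t_1,
\end{equation}
whenever $s\ge-1$, $|x|_*\le N$, and $|\hat\rho\cdot x|\le2N$.

Let $S'_t$ be the lower set of the driven process $h^\flat$ at time $1+(t-n)/N^2$. In these units its rates are $c_t(e)$. Let
\[
\mathcal W=\{x\in\Z^3:|x|_*\le N/10,\ |\hat\rho\cdot x|\le N\}.
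\]
As long as $h^\flat$ has the prescribed accuracy, we have $b_t\ge a_1/2$ on $\mathcal Z$. Additions in $\mathcal W$ then have rate at least one, and removals have rate at most one. Distinct nodes of $\mathcal W$ are not periodic copies of each other. So we can couple the processes in such a way that, while this holds, $S'$ adds an addable node of $\mathcal W$ whenever its in-clock rings, and removes a node of $\mathcal W$ only when its out-clock rings.

A node outside the lower set $S'$ has at most three neighbors in $S'$, and exactly three only if it is addable. A removable node has exactly three. Hence an update at $x\in\mathcal W$ preserves the inclusion $S\subset S'$ at $x$, provided it holds at the neighbors of $x$.

Suppose that $h^\flat$ has the prescribed accuracy throughout. By \eqref{eq:below}, the inclusion holds on $\mathcal W$ at time $n-N^2/100$. It holds at the lateral neighbors of $\mathcal W$ from then until $t_1$. The nodes just above $\mathcal W$ are not in $S$, and those just below it are in $S'$. So $S_{t_1}\cap\mathcal W\subset S'_{t_1}$. But $0\in S_{t_1}$, whereas $S'_{t_1}$ has height at most $(-2\eta+o(1))M<0$ at the origin. Thus the pair $(n,x_1)$ occurs with probability at most $\exp(-(\log N)^{6/5})$, as required.
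\end{proof}

\subsection{The extinction time}

\begin{corol}\label{cor:time}
Let $\Omega\subset\R^3$ be a bounded open convex set containing $0$, and let $T_L$ be the extinction time of graph cut descent started from $L\Omega\cap\Z^3$. There is $T_\Omega\in(0,\infty)$ such that, for every $\delta>0$, w.o.p.\ $|T_L/L^2-T_\Omega|\le\delta$.
\end{corol}

\begin{proof}
First we show that $T_L\le CL^2$ w.o.p. The set $\Gamma$ of the previous proof lies over a bounded box. Let $\Phi=\one\cdot x+a|x|^2+\kappa t$. Choose $a>0$ so small that $\nabla\Phi$ is regular on the box, and then $\kappa>0$ with $\kappa<2a\tr A(\nabla\Phi)$ there. By (V1), for all $\epsilon,T>0$, the function $\Phi-\epsilon/(T-t)$ attains its maximum over $\Gamma\cap\{t<T\}$ at $t=0$. So $\Gamma$ is bounded in time.

Now let $u_0=\max(1-\gamma_\Omega,-1)$, where $\gamma_\Omega$ is the gauge of $\Omega$. For $|b|<1$, put
\[
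T^-(b)=\sup\{t:\max u(t,\cdot)>b\},\qquad T^+(b)=\sup\{t:\max u(t,\cdot)\ge b\}.
\]
We have $0<T^+(b')\le T^-(b)\le T^+(b)$ for $b<b'$. Hence $T^-(b)=T^+(b)$ for all but countably many $b$. For such $b$, Theorem~\ref{thm:main}, applied to $u-b$, shows that $T_{(1-b)L}/L^2$ concentrates at this value. The value is finite by the first paragraph. We take $T_\Omega=T^+(b)/(1-b)^2$.
\end{proof}

\begin{remark}
By \cite[Lemma 1]{CMST}, it follows that the Ising Glauber dynamics in a cube, with plus boundary conditions and inverse temperature at least $C\log L$, has cutoff at a constant times $L^2$.
\end{remark}

\subsection{Higher dimensions}

Graph cut descent is defined on $\Z^d$ with the thresholds $d$ and $d+1$. The construction of Section~\ref{sec:edge} also gives a lower bound on the extinction time there. Together with the upper bound of Lacoin \cite{La}, it shows that $T_L=L^2(\log L)^{O(1)}$ with probability tending to one.

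\begin{theorem}\label{thm:highd}
Let $d\ge2$, and let $T_L$ be the extinction time of a cube of side $L\ge2$ in $\Z^d$. Then $\mathbb P(T_L\le t)\le C_d\,(1+\sqrt{t\log L})/L$.
\end{theorem}

\begin{proof}
We may assume that $L$ is even and $t\le L^2$. Center the cube, with half-integer coordinates. The seam consists of the nodes for which $J(x)=\{i:|x_i|=\frac12\}$ is nonempty. Outward neighbors are obtained by increasing some $|x_i|$, and the other $d$ neighbors are inward.

Let $Y_t\subset S_t$ start from the cube and evolve among the sets that are closed under inward steps. Off the seam, it flips as in Lemma~\ref{lem:box}. A trim at an exposed seam node $x$ removes all nodes from which $x$ can be reached by inward steps. The removed nodes lie in the slice $\{y:y_i=x_i\text{ for }i\notin J(x)\}$, and no node of this slice is ever added again.

A lower set in a cube of dimension $k\ge2$ is encoded by a Lipschitz height function. So there are at most $e^{CL^{d-1}}$ states. Likewise, a state has at most $K_xL^{-d-2}$ preimages under the trim at $x$, where $\log K_x=CL^{|J(x)|-1}\log L$.

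Let $p$ be the law of $Y_t$, let $H$ be its entropy, and let $\mathcal I=\sum(p-p')(\log p-\log p')$, summed over pairs of states that differ by a flip. Write $Y^x$ for the result of the trim at $x$. Using $a\log(a/b)\ge-a\log K-b/K$, we find
\[
\frac{dH}{dt}=\mathcal I+\sum_{Y,x}p(Y)\log\frac{p(Y)}{p(Y^x)}\ge\mathcal I-\sum_{Y,x}p(Y)\log K_x-L^{-2}.
\]
Each seam node triggers at most one trim, and $O(L^{d-k})$ nodes have $|J(x)|=k$. Hence $\int_0^t\mathcal I\le CL^{d-1}\log L$.

Let $F_t$ be the number of removals minus the number of additions, counting flips only. At most $CL^{d-1}$ flips are available in any state. The Cauchy--Schwarz inequality gives
\[
\E F_t\le\int_0^t\sum|p-p'|\le CL^{d-1}\sqrt{t\log L}.
\]

Finally, split the cube into orbits of the $2^d$ coordinate reflections. The contribution of an orbit to $F_t$ is the number of its nodes that are absent and were last removed by a flip. In particular $F_t\ge0$. Consider an orbit off the seam, and the first trim that removes one of its nodes. The mirror image of that node in the orthant of the trigger is already absent through a flip, and it never returns. So every empty orbit off the seam contributes at least one. Hence $F_t\ge(L/2-1)^d$ on $\{T_L\le t\}$, and Markov's inequality completes the proof.
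\end{proof}

\section{Discussion and open questions}\label{sec:disc}

The graph processes of \cite{vGGOB} can freeze when their parameters are small. Graph cut descent on $\Z^3$ keeps moving because it makes random moves that leave the cut unchanged. The entropy of these moves determines the surface tension of the limit flow.

Theorem~\ref{thm:main} makes no claim inside the set $\{u=0\}$ when that set develops an interior.

\begin{question}[Fattening]
Does graph cut descent have a possibly random scaling limit inside a fattened level set?
\end{question}

The proof of Theorem~\ref{thm:dim} is not specific to three dimensions, but Lemma~\ref{lem:wilson} and the determinantal estimates are.

\begin{question}[Higher dimensions]
Is there a scaling limit on $\Z^d$ for $d\ge4$? For which slopes is the mobility positive?
\end{question}

\begin{question}[Rates]
Is $\mu$ smooth, and does Theorem~\ref{thm:main} hold with an algebraic rate? Our argument would need a quantitative form of Corollary~\ref{cor:fd}.
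\end{question}

\appendix

\section{The continuum case}\label{app:cont}

\begin{lemma}\label{lem:comp}
Every viscosity subsolution of \eqref{eq:MCF} is a weak subsolution. Let $v$ and $-v'$ be bounded weak subsolutions on $[0,T]\times\R^3$, each constant for large $|x|$. If $v\le v'$ at $t=0$, then $v\le v'$ for $t<T$.
\end{lemma}

\begin{proof}
For the first statement we only need (V2). Let $z=x_0-y$ be non-regular. The matrix $D^2\Theta(z)$ is diagonal, with entries $12z_k^2$. So it suffices to show that, if $z_k\ne0$, then
\[
A(p)_{kk}=\sum_i\pi\mu\cot(\pi\rho_i)(\delta_{ik}-\rho_i)^2\to0
\]
as the regular vector $p$ tends to $\nabla\Theta(z)$. In this limit $\mu\to0$, which handles the terms in which $\rho_i$ has a limit in $(0,1)$. In the other terms the coefficient is bounded and $\delta_{ik}-\rho_i\to0$.

Suppose the comparison fails. For small $\epsilon>0$ and then large $\lambda$, the function
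\[
v(t,x)-v'(s,y)-\lambda\Theta(x-y)-\lambda(t-s)^2-\frac\epsilon{T-t}
\]
attains a positive maximum at a point with $s,t\in(0,T)$.

If $x-y$ is not regular, (V2) gives $2\lambda(t-s)+\epsilon/(T-t)^2\le0$ and $2\lambda(s-t)\le0$, which is impossible. Otherwise $p=\lambda\nabla\Theta(x-y)$ is regular, and $A$ is continuous near $p$ by Corollary~\ref{cor:fd}. The theorem on sums \cite[Theorem 3.2]{CIL} and (V1) then give matrices $X\le Y$ with
\[
\frac\epsilon{(T-t)^2}\le\tr\big(A(p)(X-Y)\big)\le0 .
\]
This is again a contradiction.
\end{proof}

Uniqueness follows. For existence, let $A_k(p)=\int R^TA(Rp)R\,d\lambda_k(R)$, where the $\lambda_k$ are smooth probability densities on $SO(3)$ whose supports shrink to the identity. The $A_k$ are uniformly bounded, nonnegative, homogeneous of degree zero, and continuous for $p\ne0$, and $A_k(p)p=0$. By \cite{CGG}, the corresponding geometric equations have solutions $u_k$ with the given data.

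Comparison with translates gives a common modulus of continuity in space. Comparison with monotone functions of $|x-y|^2+Ct$ gives one in time. It also gives a common compact set outside which the $u_k$ are constant on $[0,T]$. So a subsequence converges locally uniformly. The relaxed limits of $\tr(A_k(p)X)$ lie between the two envelopes of $\tr(A(p)X)$. By stability \cite[Section 6]{CIL}, the limit solves \eqref{eq:MCF}.

\section{Calculation of line statistics on the torus}\label{app:det}

\begin{proof}[Proof of Lemma~\ref{lem:torus}]
Choose $\rho'\in\Sigma$ with $|\rho'-\rho|\le C/N$ and $N\rho'_i\in\Z+\frac13$ for all $i$. Let $\mathsf P$ be the law on all $N$-periodic tilings in which a mark of direction $e_i$ has weight $a_i=\sin(\pi\rho_i')$.

We use Kasteleyn's formula on the torus; see \cite{KOS}. It writes $\mathsf P$ as a combination of four signed determinantal measures, with coefficients of modulus at most $\frac12$. Their kernels come from the inverses of the Kasteleyn matrices with periodic or antiperiodic boundary conditions. In Fourier variables these matrices are $a_3+z(a_1+a_2\zeta)$, where $z^N=\pm1$, $\zeta^N=\pm1$, and $\zeta$ is dual to translation by $e_3$.

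Averaging over $z$, we find that on a line of direction $e_3$ each kernel $K$ is the Fourier multiplier
\[
\frac1{1\pm r(\zeta)^N},\qquad r(\zeta)=\frac{a_1+a_2\zeta}{a_3}.
\]
For $\zeta=e^{i\phi}$, the law of cosines gives $|r|^2-1=2a_1a_2a_3^{-2}(\cos\phi+\cos\pi\rho_3')$. So $|r|<1$ exactly on the arc $|\phi-\pi|<\pi\rho_3'$. Moreover $|\log|r||\ge c\,\mathrm d(\phi)$, where $\mathrm d(\phi)$ is the distance to the endpoints of the arc. By the choice of $\rho'$, all frequencies have $\mathrm d(\phi)\ge\pi/(3N)$.

Hence the four matrices are invertible, and the multiplier is within $Ce^{-cN\mathrm d(\phi)}$ of the indicator function of the arc. Thus $K=\Pi+R$, where $\Pi$ is the Fourier projection onto the arc and $R$ has trace norm $\|R\|_1\le C$. The other two directions are symmetric.

Let a subscript $I$ denote restriction to a set $I$ of edges of the line. Then $0\le\Pi_I\le1$ and $\tr\Pi_I=\rho_3|I|+O(1)$. If $I$ is a union of $k$ intervals, the bound $|\Pi(x,y)|\le C/\operatorname{dist}(x,y)$ gives
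\[
\tr(\Pi_I-\Pi_I^2)=\sum_{x\in I,\,y\notin I}|\Pi(x,y)|^2\le Ck\log N .
\]
We use $|\det(1+X)|\le e^{\|X\|_1}$ and, for $0\le x\le1$, the inequality $\log(1+(e^\lambda-1)x)\le\lambda x+e^{2|\lambda|}x(1-x)$. They give
\[
|\det(1+(e^\lambda-1)K_I)|\le e^{Ce^{|\lambda|}}\det(1+(e^\lambda-1)\Pi_I)\le\exp\big(\lambda\rho_3|I|+Ce^{2|\lambda|}k\log N\big).
\]
This is (a) for $\mathsf P$ and $\rho$. For an arbitrary set $I$, bounding each singular value $x$ by $e^{x-1}$ gives
\[
|\det(1-K_I)|\le\exp\big(\|1-K_I\|_1-|I|\big)\le Ce^{-c|I|}.
\]
Hence $\mathsf P(n(I)=0)\le Ce^{-c|I|}$.

In a periodic tiling, all parallel lines carry the same number of marks. Apply the first estimate to one full line of each direction. With probability at least $\frac12$, the densities are within $CN^{-1}\log N$ of $\rho$. So some such value $\hat\rho$ has probability at least $cN^{-2}$, and conditioning on it gives $\nu^N$. This proves (a), and also
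\[
\nu^N(n(I)=0)\le CN^2e^{-c|I|}.
\]

For (b), let $n\le N$ be a power of two larger than a suitable constant $n_0$. Divide a line into $\lfloor N/n\rfloor$ blocks of length $n$ and a remainder. The probability that at least $m=\lceil Nn^{-7}\rceil$ blocks have no marks is at most
\[
CN^2(en^6)^me^{-cnm}\le\exp(-cN^{1/7}),
\]
because $nm\ge\max(n,Nn^{-6})\ge N^{1/7}$. A gap with length in $[4n,8n)$ contains a block without marks. After a union bound over $n$ and over the lines, we obtain
\[
\sum\ell^6\le(8n_0)^5N+\sum_n(8n)^6Nn^{-7}\le CN .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{AT} A. Aggarwal and F. Toninelli, Mixing times for Glauber dynamics of lozenge tilings of the hexagon, arXiv:2605.26664.
\bibitem{BS} G. Barles and P. E. Souganidis, A new approach to front propagation problems: theory and applications, \emph{Arch. Ration. Mech. Anal.} 141 (1998).
\bibitem{CMST} P. Caputo, F. Martinelli, F. Simenhaus, and F. L. Toninelli, ``Zero'' temperature stochastic 3D Ising model and dimer covering fluctuations: a first step towards interface mean curvature motion, \emph{Comm. Pure Appl. Math.} 64 (2011); arXiv:1007.3599.
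\bibitem{CDM} A. Chambolle, D. De Gennaro, and M. Morini, Discrete-to-continuum crystalline curvature flows, arXiv:2403.04725.
\bibitem{CSS} L. Chayes, R. H. Schonmann, and G. Swindle, Lifshitz' law for the volume of a two-dimensional droplet at zero temperature, \emph{J. Stat. Phys.} 79 (1995).
\bibitem{CGG} Y.-G. Chen, Y. Giga, and S. Goto, Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations, \emph{J. Differential Geom.} 33 (1991).
\bibitem{CF} S. Chhita and P. L. Ferrari, A combinatorial identity for the speed of growth in an anisotropic KPZ model, \emph{Ann. Inst. Henri Poincar\'e D} 4 (2017); arXiv:1508.01665.
\bibitem{CKP} H. Cohn, R. Kenyon, and J. Propp, A variational principle for domino tilings, \emph{J. Amer. Math. Soc.} 14 (2001).
\bibitem{CIL} M. G. Crandall, H. Ishii, and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, \emph{Bull. Amer. Math. Soc.} 27 (1992).
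\bibitem{Cr} G. E. Crooks, Entropy production fluctuation theorem and the nonequilibrium work relation for free energy differences, \emph{Phys. Rev. E} 60 (1999).
\bibitem{DOPT} A. De Masi, E. Orlandi, E. Presutti, and L. Triolo, Glauber evolution with Kac potentials I, \emph{Nonlinearity} 7 (1994).
\bibitem{Fo} R. Forman, Bochner's method for cell complexes and combinatorial Ricci curvature, \emph{Discrete Comput. Geom.} 29 (2003).
\bibitem{FS} T. Funaki and H. Spohn, Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model, \emph{Comm. Math. Phys.} 185 (1997).
\bibitem{vGGOB} Y. van Gennip, N. Guillen, B. Osting, and A. L. Bertozzi, Mean curvature, threshold dynamics, and phase field theory on finite graphs, \emph{Milan J. Math.} 82 (2014); arXiv:1307.0045.
\bibitem{IS} H. Ishii and P. E. Souganidis, Generalized motion of noncompact hypersurfaces with velocity having arbitrary growth on the curvature tensor, \emph{Tohoku Math. J.} 47 (1995).
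\bibitem{KS} M. A. Katsoulakis and P. E. Souganidis, Generalized motion by mean curvature as a macroscopic limit of stochastic Ising models with long range interactions and Glauber dynamics, \emph{Comm. Math. Phys.} 169 (1995).
\bibitem{KOS} R. Kenyon, A. Okounkov, and S. Sheffield, Dimers and amoebae, \emph{Ann. of Math.} 163 (2006).
\bibitem{KL} C. Kipnis and C. Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.
\bibitem{La} H. Lacoin, Approximate Lifshitz law for the zero-temperature stochastic Ising model in any dimension, \emph{Comm. Math. Phys.} 318 (2013).
\bibitem{LST1} H. Lacoin, F. Simenhaus, and F. L. Toninelli, Zero-temperature 2D stochastic Ising model and anisotropic curve-shortening flow, \emph{J. Eur. Math. Soc.} 16 (2014).
\bibitem{LST2} H. Lacoin, F. Simenhaus, and F. L. Toninelli, The heat equation shrinks Ising droplets to points, \emph{Comm. Pure Appl. Math.} 68 (2015).
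\bibitem{LT1} B. Laslier and F. L. Toninelli, Lozenge tiling dynamics and convergence to the hydrodynamic equation, \emph{Comm. Math. Phys.} 358 (2018).
\bibitem{LT2} B. Laslier and F. L. Toninelli, The mixing time of the lozenge tiling Glauber dynamics, \emph{Ann. H. Lebesgue} 6 (2023).
\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.
\bibitem{LL} T. Laux and J. Lelmi, Large data limit of the MBO scheme for data clustering: convergence of the dynamics, arXiv:2209.05837.
\bibitem{Lif} I. M. Lifshitz, Kinetics of ordering during second-order phase transitions, \emph{Soviet Phys. JETP} 15 (1962).
\bibitem{Lig} T. M. Liggett, \emph{Interacting Particle Systems}, Springer, 1985.
\bibitem{LRS} M. Luby, D. Randall, and A. Sinclair, Markov chain algorithms for planar lattice structures, \emph{SIAM J. Comput.} 31 (2001).
\bibitem{PW} Y. Peres and P. Winkler, Can extra updates delay mixing?, \emph{Comm. Math. Phys.} 323 (2013).
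\bibitem{Sh} S. Sheffield, Random surfaces, \emph{Ast\'erisque} 304 (2005).
\bibitem{Sp} H. Spohn, Interface motion in models with stochastic dynamics, \emph{J. Stat. Phys.} 71 (1993).
\bibitem{Wi} D. B. Wilson, Mixing times of lozenge tiling and card shuffling Markov chains, \emph{Ann. Appl. Probab.} 14 (2004).
\end{thebibliography}

\end{document}
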